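\documentclass[11pt, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\renewcommand{\O}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\rhobar}{{\overline\rho}}
\newcommand{\sbar}{{\overline\sigma}}
\newcommand{\on}{\operatorname}
\newcommand{\ad}{\on{ad}^0}
\newcommand{\GL}{\on{GL}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\ord}{{\on{ord}}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
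\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Density of Geometric Deformations of Odd Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gouv\^ea and Mazur showed that geometric representations are Zariski dense in unobstructed deformation spaces of two-dimensional modular representations. We prove the analogous density theorem for odd representations valued in a reductive group of any type, when $p$ is large and split and the residual representation has large image and is maximally non-split at $p$. The theorem covers every irreducible component, and assumes neither automorphy nor the vanishing of a Selmer group. The main new tool is a form of the infinite fern which needs only one isolated crystalline point and moves by one simple reflection at a time.
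\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two theorems from around 2000 describe how an odd representation
\[
\rhobar:\on{Gal}(\overline\QQ/\QQ)\to\GL_2(\overline{\mathbf F}_p)
\]
is related to geometry. Ramakrishna \cite{ram02} showed that under mild hypotheses it has a lift which is geometric in the sense of Fontaine and Mazur. Gouv\^ea and Mazur \cite{gm98} showed that when $\rhobar$ is modular and unobstructed much more is true: geometric lifts are Zariski dense in the whole deformation space, although they form a countable set. The first theorem was extended to symplectic and orthogonal groups by Booher \cite{booher}, and to general reductive groups by Patrikis \cite{patrikis} and by Fakhruddin, Khare, and Patrikis \cite{fkp}. In this paper we extend the second to general reductive groups.

Let $K$ be a totally real field, $S$ a finite set of places containing those above $p$ and $\infty$, and $\Gamma_S$ the Galois group of the maximal extension of $K$ unramified outside $S$. Let $\O$ be the ring of integers of a $p$-adic field with residue field $k$. Let $G$ be a split connected reductive group over $\O$ with irreducible root system, $G'$ its derived group, and $\mu:G\to G/G'$ the quotient map. For $\rhobar:\Gamma_S\to G(k)$, write $\ad(\rhobar)$ for the representation on $\on{Lie}G'_k$. Recall that $\rhobar$ is \emph{odd} if, for every complex conjugation, the dimension of the invariants in $\ad(\rhobar)$ is the number of positive roots.

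At a place $v$ above $p$, we call $\rhobar$ \emph{maximally non-split} if $\rhobar(\Gamma_v)$ lies in exactly one Borel subgroup of $G_{\overline k}$ and, with respect to that Borel subgroup,
\begin{equation}\label{eq:mns}
\alpha\circ\rhobar|_{\Gamma_v}\neq1\ \text{ for simple roots }\alpha,\qquad
\gamma\circ\rhobar|_{\Gamma_v}\neq\overline\chi^{-1}\ \text{ for positive roots }\gamma.
\end{equation}
Here $\chi$ is the cyclotomic character. Fix a lift $\nu:\Gamma_S\to(G/G')(\O)$ of $\mu\circ\rhobar$ which is crystalline above $p$.

\begin{thm}\label{thm:main}
Suppose that $p\geq2(\dim G'+1)$ splits completely in $K$. Let $\rhobar:\Gamma_S\to G(k)$ be odd and maximally non-split at each place above $p$, and suppose that $\ad(\rhobar)$ is absolutely irreducible over $K(\mu_p)$. Let $R$ be the universal ring for deformations $\rho$ of $\rhobar$ with $\mu\circ\rho=\nu$. Then the lifts which are crystalline above $p$, with regular Hodge-Tate cocharacters, are Zariski dense in $\Spec R$.
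\end{thm}

The irreducibility hypothesis holds if $G'(k)\subset\rhobar(\Gamma_S)$. No places are added to $S$, and the deformation problem may be obstructed. A more detailed statement is Theorem~\ref{thm:global}. It has the following consequences.

\begin{cor}\label{cor:main}
Keep the hypotheses of Theorem~\ref{thm:main}.
\begin{enumerate}
\item Let $\rho:\Gamma_S\to G(\O')$ be any lift of $\rhobar$ with $\mu\circ\rho=\nu$, where $\O'$ is the ring of integers of a $p$-adic field. For every $n$ and every algebraic representation $W$ of $G$, the Galois module $W\otimes\O'/p^n$ is a subquotient of a finite direct sum of representations $W\circ\rho_i$, where the $\rho_i$ are regular crystalline lifts of $\rhobar$ unramified outside $S$.
\item If $R$ is reduced, then for a Zariski dense set of regular crystalline lifts $\rho$, no non-zero class in $H^1(\Gamma_S,\ad(\rho))[\frac1p]$ is crystalline at all places above $p$. In particular the adjoint Bloch-Kato Selmer group of $\rho$ vanishes.
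\end{enumerate}
\end{cor}

We next compare this with earlier work, and then outline the proof.

\subsection{The Infinite Fern and Geometric Lifts}

The argument of \cite{gm98} is known as the infinite fern. A modular point of the deformation space lies on two Coleman families, each modular point of those families lies on a second family, and so on. B\"ockle \cite{bockle} extended the result to many obstructed cases. Chenevier \cite{chenevier} developed the fern in higher rank, and treated Hilbert modular forms and unitary groups in three variables. For unitary groups of any rank, density theorems were proved by Emerton and Pa\v sk\=unas \cite{ep}, by Hellmann, Margerin, and Schraen \cite{hms} using work of Allen \cite{allen}, and by Hernandez and Schraen \cite{hs}.

All of these results rest on automorphic forms. In the higher rank fern, automorphic forms supply an eigenvariety, and also the vanishing of the adjoint Selmer group at its classical points (see \cite{nt}). The vanishing turns a local computation, that the trianguline tangent spaces for the various refinements span, into a global one. For a general group these inputs are not available. For example, every non-trivial irreducible representation of $F_4$ or $E_8$ has a repeated weight, so the known vanishing theorems for $\GL_n$ do not apply. Trianguline varieties for reductive groups were studied by de Daruvar \cite{daruvar} and by Conti, Moakher, and Quast \cite{cmq}, who were motivated by the local density question.

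To our knowledge, Theorem~\ref{thm:main} is the first global density theorem for general $G$ with no automorphy or Selmer hypothesis. The vanishing of Selmer groups appears instead as a conclusion, in Corollary~\ref{cor:main}(2).

\begin{remark}
The hypotheses can be met for adjoint groups of types $A_1$, $B_n$, $C_n$, $D_{2n}$, $G_2$, $F_4$, $E_7$, and $E_8$. A theorem of Moret-Bailly \cite[Proposition 3.2]{calegari} realizes $G(k)$ over a totally real field in which $p$ splits completely, with prescribed decomposition groups at $p$ and $\infty$.
\end{remark}

\begin{remark}
We do not treat primes which fail to split completely, or arbitrary behavior of $\rhobar$ at $p$. We also do not show that the lifts are motivic. The bound on $p$ and the hypotheses on $\rhobar$ are used only to find one suitable point on each component. The density criterion itself, Theorem~\ref{thm:local}, holds for all $p$ and makes no reference to a residual representation.
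\end{remark}

\subsection{Overview of the Proof}

The proof has a global part and a local part. The global part, in \S\ref{sec:global}, uses known methods. Potential automorphy for $\GL_n$ \cite{blggt} shows that the ordinary deformation ring is finite over weight space, by a comparison of special fibers like that of Allen and Calegari \cite{ac}. As in \cite{bockle}, it follows that every component of $\Spec R$ has the expected dimension and contains an isolated crystalline point. We learn nothing about the Selmer group at this point, and its other refinements may be critical.

The local part shows that such a point is enough. Let $Y$ be a component of the closure of the points of this kind. A triangulation $\F$ at a smooth point $x$ of $Y$ gives a map
\[
T_xY\to H^1(\F(\fg/\fb)),
\]
and $Y$ has the expected dimension as soon as this map is surjective for one pair $(x,\F)$. The dual of its cokernel is a subspace $\N$ of $H^1(\F(\fn)(1))$, a space filtered by the positive roots. For a simple root $\alpha$ we may move along a trianguline family and then replace $\F$ by its \emph{twin} at $\alpha$. If $\N$ has a component at the root $\alpha$, this makes $\N$ smaller. That step is the original mechanism of Gouv\^ea and Mazur.

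The new point is that if $\N$ has no such component, a well-chosen twin moves the components of $\N$ to the bottom of an $\alpha$-string (Lemma~\ref{lem:string}). We prove this by comparing the two triangulations at weights which are not dominant. The comparison resembles the fact that the two $p$-adic $L$-functions of a modular form interpolate the same critical values. The same lemma shows that the twin can be chosen maximally non-split, so the process continues. Since every positive root can be lowered to a simple root, $\N$ eventually vanishes. Twins are studied in \S\ref{sec:twins}, and the descent is carried out in \S\ref{sec:density}.

\section{Families of Galois Representations}\label{sec:families}

\subsection{Algebraic Groups}\label{sec:groups}

Let $L$ be a finite extension of $\QQ_p$, which we enlarge whenever we need a point to be rational. Let $H$ be a split connected reductive group over $L$ with derived group $H'$, and fix a split maximal torus $T$ and a Borel subgroup $B\supset T$. Let $r$ be the number of simple roots and $u$ the number of positive roots. Put $\fh=\on{Lie}H'$ and $\fb=\fh\cap\on{Lie}B$, and let $\fn$ be the nilradical of $\fb$. Thus $\dim\fb=r+u$, and the Killing form identifies $\fn$ with the dual of $\fh/\fb$.

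For a simple root $\alpha$, let $P_\alpha\supset B$ be the corresponding minimal parabolic subgroup, let $\fp_\alpha=\fh\cap\on{Lie}P_\alpha$, and let $\fn_\alpha$ be the span of the positive root spaces other than that of $\alpha$. The group $B$ acts on the projective line $P_\alpha/B$ with a fixed point. So there is an extension of $B$-modules
\[
0\to\alpha\to V_\alpha\to1\to0
\]
such that $P_\alpha/B$ is the variety of lines in $V_\alpha$, with the submodule as base point.

Fix a strictly dominant character $\omega$ of $T$, and let $V$ be the irreducible representation of highest weight $\omega$. Write $V\otimes V=V_{2\omega}\oplus V'$, where $V_{2\omega}$ is irreducible of highest weight $2\omega$. By a theorem of Kostant, $H/B$ is the scheme of lines in $V$ whose tensor square lies in $V_{2\omega}$. Let $\Xi$ be the union of the Weyl orbits of the roots and of the non-zero characters $2\omega-\eta$, for $\eta$ a weight of $V\otimes V$. It is a finite set of non-zero elements of the root lattice, and it contains $\omega-\eta$ for each weight $\eta\neq\omega$ of $V$.

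\subsection{Review of $(\varphi,\Gamma)$-Modules}

Let $\Gamma_p$ be the absolute Galois group of $\QQ_p$. For an affinoid algebra $A$, let $\R=\R_A$ be the relative Robba ring, with its usual element $t$. A character $\theta:\QQ_p^\times\to A^\times$ gives a rank one $(\varphi,\Gamma)$-module $\R(\theta)$. Its \emph{weight} $w(\theta)\in A$ is the derivative of $\theta$ at $1$. Write $z$ for the identity character, so that $t^m\R(\theta)=\R(z^m\theta)$. The cyclotomic character is $\chi=z|z|$, and has weight $1$.

\begin{fact}[\cite{colmez}, \cite{liu}]\label{fact:rankone}
Let $A=L$. The non-zero submodules of $\R(\theta)$ are the $t^m\R(\theta)$ for $m\geq0$, and $H^0(\R(\theta))\neq0$ if and only if $\theta=z^{-m}$ with $m\geq0$. Suppose that $\theta\notin z^\ZZ\cup\chi z^\ZZ$. Then:
\begin{enumerate}
\item $H^0(\R(\theta))=H^2(\R(\theta))=0$, and $H^1(\R(\theta))$ has dimension one;
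\item the map $H^1(\R(\theta))\to H^1(t^{-m}\R(\theta))$ is zero if $w(\theta)\in\{1,\ldots,m\}$, and is an isomorphism otherwise.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{kpx}]\label{fact:kpx}
The cohomology of a $(\varphi,\Gamma)$-module over $\R_A$ is computed by a perfect complex in degrees $[0,2]$. This complex commutes with base change and satisfies Tate duality. For the module attached to a family of representations of $\Gamma_p$, it computes Galois cohomology. Locally on $\on{Sp}A$, a rank one module is isomorphic to $\R(\theta)$ for a unique $\theta$.
\end{fact}

Call a module \emph{plain} if it is a successive extension of modules $\R(\theta)$ with $\theta\notin z^\ZZ\cup\chi z^\ZZ$ at every point. By these facts, $H^1$ of a plain module is a vector bundle of the same rank, its formation commutes with base change, and it is exact on sequences of plain modules. We use this without further comment.

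\subsection{Triangulations}

Let $X$ be a reduced equidimensional rigid space over $L$. Let $\rho:\Gamma_p\to H(\O(X))$ be a continuous homomorphism whose projection to $H/H'$ is constant on $X$. Over an affinoid mapping to $X$, we obtain a tensor functor $D$ from representations of $H$ to $(\varphi,\Gamma)$-modules. Equivalently, $D$ is an $H$-torsor over $\R$ with actions of $\varphi$ and $\Gamma$.

A \emph{triangulation} $\F$ is an invariant section of the associated $H/B$-bundle. It attaches a $(\varphi,\Gamma)$-module $\F(W)$ to each $B$-module $W$. For a character $\eta$ of $T$ we have $\F(\eta)\simeq\R(\delta_\eta)$ locally, where $\delta_\eta=\eta\circ\delta$ for a homomorphism $\delta:\QQ_p^\times\to T(A)$. We call $\delta$ the \emph{parameter} of $\F$, and $\delta|_{\ZZ_p^\times}$ its \emph{weight}. The extension $\F(V_\alpha)$ gives a class $c_\alpha(\F)\in H^1(\R(\delta_\alpha))$.

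Let $\W$ be the space of homomorphisms $\ZZ_p^\times\to T$ with the given projection to $H/H'$. It is smooth of dimension $r$, and the functions $w_\alpha=w(\delta_\alpha)$ for simple $\alpha$ are \'etale coordinates. A point of $\W$ is \emph{integral} if it is the restriction of a cocharacter $\lambda$. It is \emph{dominant} if moreover $\langle\alpha,\lambda\rangle>0$ for all simple $\alpha$.

\begin{defn}
A triangulation is \emph{generic} if at every point $\delta_\eta\notin z^\ZZ\cup\chi z^\ZZ\cup\chi^{-1}z^\ZZ$ for all $\eta\in\Xi$.
\end{defn}

This is an open condition, since $\delta_\eta(p)$ has bounded valuation on an affinoid. If $\F$ is generic and $W$ is a subquotient of $\fn$ or of $\fh/\fb$, then $\F(W)$ and $\F(W)(1)$ are plain.

For a cocharacter $\lambda$, let $Z_\lambda\subset X$ be the set of points where $\rho$ is crystalline with Hodge-Tate cocharacter $\lambda$. By \cite{berger-colmez} it is closed analytic, and over it (with the reduced structure) $D_{\on{cris}}$ is a vector bundle compatible with specialization.

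\begin{lem}\label{lem:cris}
If $x\in X$ has a generic triangulation of dominant weight $\lambda$, then $x\in Z_\lambda$.
\end{lem}

\begin{proof}
Filter a representation $W$ of $H$ by the sums of the weight spaces with $\langle\eta,\lambda\rangle\geq j$. The $j$th graded piece of $D_x(W)$ is a direct sum of unramified twists of $\R(z^j)$. An extension of de Rham modules is de Rham when every weight of the submodule exceeds every weight of the quotient (see the proof of \cite[Proposition 2.3.4]{bc}). So $\rho_x$ is de Rham with cocharacter $\lambda$, and hence potentially semistable. It is semistable because the graded pieces are crystalline.

The monodromy operator is an element of $D_{\on{st}}(\fh)$ on which Frobenius acts by $p^{-1}$. The eigenvalues of Frobenius on this space are $1$ and $\delta_\gamma(p)p^{-\langle\gamma,\lambda\rangle}$ for roots $\gamma$. None equals $p^{-1}$, by genericity.
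\end{proof}

The next construction is a local form of the trianguline variety; compare \cite{kisin}, \cite{bc}, and \cite{cmq}.

\begin{prop}\label{prop:E}
Let $\F$ be a generic triangulation at $x\in X$. There are an affinoid $E$, a map $E\to X$, and a generic triangulation over $E$ which specializes to $(x,\F)$ at some point, with the following properties at each $e\in E$. Let $y\in X$ be the image of $e$.
\begin{enumerate}
\item The ring $\widehat\O_{E,e}$ classifies Artinian points of $\widehat\O_{X,y}$ together with a lift of $\F_e$. It is the quotient of $\widehat\O_{X,y}$ by an ideal with $u$ generators.
\item Suppose that $e$ has dominant weight $\lambda$. Then a neighborhood of $y$ in $Z_\lambda$ lifts to $E$, through $e$ and with constant weight. So does every crystalline tangent vector at $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi$ be the universal character on the space $\mathcal C$ of characters of $\QQ_p^\times$. Consider $M=D(V)\otimes\R(\psi^{-1})$ near $(x,\delta_\omega)\in X\times\mathcal C$. By genericity $H^0(M)$ has dimension one at this point. So near it the cohomology of $M$ is computed by a complex of free modules whose term in degree zero has rank one. Let $E$ be the zero locus of the first differential. Over $E$ we have a generator $v$ of $H^0(M)$.

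At the given point $v$ is nowhere zero. After shrinking $E$, it is nowhere zero on a closed annulus whose $\varphi$-translates cover a neighborhood of the boundary of the disc. As $v$ is $\varphi$-invariant, it then spans a direct summand. By genericity $H^0(D(V')\otimes\R(\psi^{-2}))$ vanishes at the given point, and hence over $E$ after shrinking. Therefore $v\otimes v$ has no component in $V'$, and $v$ defines a triangulation over $E$. Shrink $E$ so that it is generic.

Conversely, a lift of $\F_e$ to an Artinian point determines a lift of $\psi$ and an invariant vector lifting $v$, and so a point of $E$. This gives the first claim of (1). If we ignore invariance, the lifts of a triangulation through a small extension with kernel $I$ form a torsor under $\F_e(\fh/\fb)\otimes I$. The relative tangent space is therefore $H^0(\F_e(\fh/\fb))=0$, and the obstructions lie in $H^1(\F_e(\fh/\fb))$, which has dimension $u$. This proves (1).

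For (2), put $m=\langle\omega,\lambda\rangle$. By genericity, $\delta_\omega(p)p^{-m}$ is a simple eigenvalue of Frobenius on $D_{\on{cris}}(V)$ at $y$. The eigenvalue and its eigenvector extend over a neighborhood of $y$ in $Z_\lambda$, and over any crystalline tangent vector. All the Hodge-Tate weights of $V$ are at most $m$, so $t^m$ times the eigenvector lies in $D(V)$. This gives the lift to $E$. The functions $w_\alpha$ are locally constant on it because the family is Hodge-Tate.
\end{proof}

\begin{defn}\label{def:good}
A \emph{good point} is a pair $\xi=(x,\F)$, with $x\in X$ and $\F$ a triangulation at $x$, such that:
\begin{enumerate}[(i)]
\item $\F$ is generic, and its weight $\lambda$ is dominant;
\item $c_\alpha(\F)\neq0$ for every simple root $\alpha$;
\item $x$ is an isolated point of $Z_\lambda$.
\end{enumerate}
\end{defn}

Condition (iii) is purely set-theoretic. The following is our density criterion. Its proof occupies \S\ref{sec:twins} and \S\ref{sec:density}.

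\begin{thm}\label{thm:local}
Suppose that $\dim X\geq r+u$. Then the Zariski closure in $X$ of the good points is a union of irreducible components. The good points at which $X$ is smooth and has no non-zero crystalline tangent vector are Zariski dense in these components.
\end{thm}

\section{Producing Good Points}\label{sec:global}

In this section we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:local}, keeping its hypotheses. Take $H=\prod_{v|p}G$, and let $B$ be a product of Borel subgroups lifting those which contain the groups $\rhobar(\Gamma_v)$. The numbers $r$ and $u$ refer to $H$. Since $p$ splits completely, restriction to the places above $p$ turns a lift of $\rhobar$ into a homomorphism from $\Gamma_p$ to $H$.

\subsection{Ordinary Deformations}

The ring $R$ exists because $H^0(\Gamma_S,\ad(\rhobar))=0$. It is a quotient of a power series ring over $\O$ in $h^1$ variables by $h^2$ elements, where $h^i=\dim H^i(\Gamma_S,\ad(\rhobar))$. Oddness and the global Euler characteristic formula give $h^1-h^2=r+u$. Hence for each minimal prime $\mathfrak q$ of $R$,
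\begin{equation}\label{eq:lower}
\dim R/\mathfrak q\geq1+r+u.
\end{equation}

Fix a lift over $R$ representing the universal deformation. Let $R^\ord$ be the complete local $R$-algebra which classifies $\Gamma_p$-fixed points of $H/B$ lifting the base point. The relative tangent and obstruction spaces are $H^0$ and $H^1$ of $\Gamma_p$ acting on $(\fh/\fb)_k$. The corresponding $H^2$ vanishes by \eqref{eq:mns}, so their dimensions differ by $u$. Thus
\begin{equation}\label{eq:ordlower}
\dim R^\ord/\mathfrak qR^\ord\geq\dim R/\mathfrak q-u.
\end{equation}
The projection to $T$, restricted to inertia, makes $R^\ord$ an algebra over a power series ring $\Lambda$ over $\O$ in $r$ variables. The generic fiber of $\Lambda$ is a component of $\W$.

\subsection{Finiteness}

We will show that $R^\ord$ is finite over $\Lambda$. Put $n=\dim G'$. For a $p$-adic field $F$ and a residual representation $\Gamma_F\to\GL_n(k)$, let $R_F^{\text{ss-ord}}$ be the reduced, $\O$-flat quotient of the lifting ring defined in \cite[\S1.4]{blggt} for the weights $n-1,n-3,\ldots,1-n$. Its characteristic zero points are the lifts which are conjugate to an upper triangular representation with diagonal $\chi^{n-1},\chi^{n-3},\ldots,\chi^{1-n}$ on inertia.

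\begin{fact}[{\cite[Proposition 3.3.1 and Theorem 2.4.2]{blggt}}]\label{fact:blggt}
Let $M$ be an imaginary CM field not containing $\mu_p$, with $p\geq2(n+1)$. Let $\sbar:\Gamma_M\to\GL_n(k)$ be polarized, with multiplier the quadratic character of $M/M^+$, and absolutely irreducible over $M(\mu_p)$.
\begin{enumerate}
\item Over some finite CM extension of $M$, which may be chosen linearly disjoint from any given finite extension, $\sbar$ and its multiplier arise from an ordinary, regular algebraic, polarized cuspidal automorphic representation.
\item Suppose they arise from such a representation $\pi$ over $M$. Let $S'$ be a finite set of places of $M^+$ which split in $M$, containing those above $p$ and those where $\pi$ ramifies. Consider the polarized deformations with the same multiplier which are unramified outside $S'$ and factor through $R^{\textup{ss-ord}}_{M_w}$ for $w|p$. Their universal ring is finite over $\O$.
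\end{enumerate}
\end{fact}

The adjoint representation of a $G$-valued lift need not have distinct Hodge-Tate weights. This does no harm in characteristic $p$, by the next lemma. A similar flatness result over weight space appears in \cite[\S3]{thorne}.

\begin{lem}\label{lem:flat}
Suppose that $\mu_p\subset F$ and $[F:\QQ_p]\geq n^2$. Let $\sigma:\Gamma_F\to\GL_n(k[[\tau]])$ be residually trivial, and suppose that it preserves a full flag of direct summands with unramified graded pieces. Then $\sigma$ factors through $R_F^{\textup{ss-ord}}$.
\end{lem}

\begin{proof}
Let $C$ classify upper triangular lifts of the trivial representation whose $i$th diagonal character is $\chi^{n+1-2i}$ times the unramified character with value $1+u_i$ on Frobenius. It suffices to show that $C$ is $\O$-flat. Indeed, $\sigma$ is a specialization of a conjugate of the universal lift over $C[[\tau]]$. If $C$ is flat, then over the reduced quotient of $C[[\tau]]$ this conjugate factors through $R_F^{\text{ss-ord}}$.

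By Demushkin's theorem, the maximal pro-$p$ quotient of $\Gamma_F$ has $g=[F:\QQ_p]+2$ generators and the single relation $a_1^q[a_1,a_2]\cdots[a_{g-1},a_g]$, where $q\geq3$ is a power of $p$. For $i<j$, collect the $(i,j)$ entries of the generators into a vector $y_{ij}$ of length $g$. Then $C=\O[[u_i,y_{ij}]]/(f_{ij})$, where the $f_{ij}$ for $i<j$ are the entries of the relation. Over $k$, the series $f_{ij}$ begins with the quadratic form
\[
Q_{ij}=(u_i-u_j)\langle c,y_{ij}\rangle+\sum_{i<l<j}\langle y_{il},y_{lj}\rangle.
\]
Here $\langle\cdot,\cdot\rangle$ is the standard symplectic form on $k^g$, and $c\neq0$ records the images of the generators in the unramified quotient.

Choose mutually orthogonal hyperbolic pairs $(c,c')$ and $(e_{ij},e'_{ij})$ for $j\geq i+2$. We restrict to a linear subspace with coordinates $s_{ij}$ for $i<j$, as follows. Put $u_n=0$ and $u_i-u_{i+1}=s_{i,i+1}$. Starting from zero, add $s_{i,i+1}c'$ to $y_{i,i+1}$. For $j\geq i+2$, add $s_{ij}e_{ij}$ to $y_{i,i+1}$ and add $s_{ij}e'_{ij}$ to $y_{i+1,j}$. On this subspace $Q_{ij}=s_{ij}^2$, so there the $f_{ij}$ cut out an Artinian scheme. Hence a uniformizer of $\O$ and the $f_{ij}$ form a regular sequence, and $C$ is flat.
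\end{proof}

\begin{prop}\label{prop:finite}
The ring $R^\ord$ is finite over $\Lambda$.
\end{prop}

\begin{proof}
Suppose not. After extending $k$, there is a local homomorphism $R^\ord/\m_\Lambda R^\ord\to k[[\tau]]$ with infinite image. Let $\sigma:\Gamma_S\to\GL_n(k[[\tau]])$ be the resulting lift of $\sbar=\ad(\rhobar)$. Above $p$ it preserves a full flag, and inertia acts on the graded pieces through $k^\times$.

The Killing form is non-degenerate by the bound on $p$, so $\sigma$ is orthogonal. Over any imaginary CM extension $M$ of $K$ it is therefore polarized, with multiplier the quadratic character of $M/M^+$ \cite[\S1.1]{blggt}. By Fact~\ref{fact:blggt}(1), choose $M$ linearly disjoint from the field cut out by $\sbar$ and $\mu_p$, such that $\sbar$ is ordinarily automorphic over $M$.

These properties persist under suitably disjoint solvable base change \cite[Lemmas 2.2.2 and A.2.1]{blggt}. So we may assume that the places of $M^+$ above finite places of $S$, and those where the automorphic representation ramifies, split in $M$. We may also assume that for $w|p$ the field $M_w$ contains $\mu_p$, has degree at least $n^2$, and trivializes $\sbar$. By Lemma~\ref{lem:flat}, $\sigma|_{\Gamma_M}$ is then classified by a map from the finite $\O$-algebra of Fact~\ref{fact:blggt}(2). This map has image $k$. Hence $\sigma$ has finite image, and its traces lie in $k$.

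Since the Killing form is non-degenerate, $\ad(\rhobar)$ is a direct summand of $\on{End}(\sbar)$. Comparing tangent spaces shows that the universal deformation ring of $\sbar$ surjects onto $R$. That ring is topologically generated by traces, so $R\to k[[\tau]]$ has image $k$. Our lift of $\rhobar$ is therefore constant. It has only one fixed point on $H/B$, so the fixed point is constant too. This contradicts the choice of homomorphism.
\end{proof}

\subsection{The Global Theorem}

Fix a minimal prime $\mathfrak q$ of $R$. By Proposition~\ref{prop:finite}, both \eqref{eq:lower} and \eqref{eq:ordlower} are equalities, and $\Spec R^\ord/\mathfrak qR^\ord\to\Spec\Lambda$ is finite and surjective. In particular $p\notin\mathfrak q$. Let $X$ be the rigid generic fiber of $R/\mathfrak q$. Its completed local rings are those of $(R/\mathfrak q)[\frac1p]$ at maximal ideals, so it is reduced and equidimensional of dimension $r+u$.

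\begin{prop}\label{prop:goodpoint}
The space $X$ has a good point.
\end{prop}

\begin{proof}
Since $\nu$ is crystalline and $X_*(T)$ surjects onto $X_*(H/H')$, the ring $\Lambda$ has an integral point $\lambda$. We may change $\lambda$ by $p-1$ times any cocharacter of $T\cap H'$. So we may assume that $\lambda$ is dominant and that $|\langle\eta,\lambda\rangle|\geq2$ for all $\eta\in\Xi$. Choose a point of $R^\ord/\mathfrak qR^\ord$ above $\lambda$, with values in the ring of integers $\O'$ of a $p$-adic field. It gives $x\in X$ and a triangulation $\F$ of weight $\lambda$.

The characters $\delta_\eta$ take values in $\O'^\times$. If $\delta_\eta=z^a\chi^b$ with $|b|\leq1$, then $a=0$ and $\langle\eta,\lambda\rangle=b$. Hence $\F$ is generic.

The class $c_\alpha(\F)$ comes from $H^1(\Gamma_p,\O'(\delta_\alpha))$, which is torsion free by \eqref{eq:mns}. Its reduction is non-zero, as otherwise $\rhobar$ would fix a second point of $P_\alpha/B$. So $c_\alpha(\F)\neq0$.

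Finally, let $y\in Z_\lambda$ be close to $x$. By Proposition~\ref{prop:E}(2), $y$ has a triangulation of weight $\lambda$ for which $\delta_\omega(p)$ is a unit. Then $\R(\delta_\omega)\to D_y(V)$ is a map of \'etale modules, so the triangulation comes from a $\Gamma_p$-fixed point of $H/B$. By properness this point is integral, and it reduces to the unique point fixed by $\rhobar$. So $y$ comes from a point of $R^\ord$ above $\lambda$. There are only finitely many of these, and so $x$ is isolated in $Z_\lambda$.
\end{proof}

We can now record the full result.

\begin{thm}\label{thm:global}
Under the hypotheses of Theorem~\ref{thm:main}, $R$ is a flat complete intersection over $\O$ of relative dimension $r+u$. Every irreducible component of $\Spec R$ contains a Zariski dense set of regular crystalline points at which $\Spec R_{\on{red}}[\frac1p]$ is regular and has no non-zero crystalline tangent vector.
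\end{thm}

\begin{proof}
The first sentence holds because \eqref{eq:lower} is an equality and no minimal prime contains $p$. By Proposition~\ref{prop:goodpoint} and Theorem~\ref{thm:local}, the good points described in that theorem are dense in a component of $X$. An element of the domain $R/\mathfrak q$ which vanishes at all of them is zero in the completed local ring at a smooth point, so it is zero. These points are therefore dense in $\Spec R/\mathfrak q$, and they remain so after we discard those lying on other components of $\Spec R$. They are regular and crystalline by Lemma~\ref{lem:cris}.
\end{proof}

This contains Theorem~\ref{thm:main}. It also gives Corollary~\ref{cor:main}(2), since the tangent space to $\Spec R[\frac1p]$ at $\rho$ is $H^1(\Gamma_S,\ad(\rho))[\frac1p]$. For part (1), note that the kernels $\fp_i$ of the regular crystalline points have zero intersection in the compact ring $R_{\on{red}}$. So some finite intersection $J$ of them lies in the kernel of $R_{\on{red}}\to\O'/p^n$. Then $W\otimes\O'/p^n$ is a quotient of a finite sum of copies of $W\otimes R_{\on{red}}/J$, which embeds in the finite sum $\bigoplus_iW\otimes R_{\on{red}}/\fp_i$.

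\section{Leaves and Twins}\label{sec:twins}

We return to the setting of \S\ref{sec:families}, and assume from now on that $\dim X\geq r+u$.

\subsection{Leaves}

Let $\Omega\subset\W$ be a small closed polydisc in the coordinates $w_\alpha$, centered at an integral point $\lambda_0$. There is an integer $N\geq1$ such that $\Omega$ contains an integral point with any prescribed coordinates $w_\alpha\equiv\langle\alpha,\lambda_0\rangle\pmod N$. In particular the dominant weights are Zariski dense in $\Omega$. They are also Zariski dense in each slice $w_\alpha=m$, for $m$ a positive integer in this congruence class.

\begin{lem}\label{lem:accumulate}
Let $\xi$ be a good point. Then $\dim X=r+u$. There are arbitrarily small choices of $E$ in Proposition~\ref{prop:E} which are finite over a polydisc $\Omega$ and equidimensional of dimension $r$, and in which every point of dominant weight is good. These points are Zariski dense in $E$.
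\end{lem}

\begin{proof}
By Proposition~\ref{prop:E}(1), $E\to X$ is unramified, and all components of $E$ have dimension at least $\dim X-u\geq r$. By Lemma~\ref{lem:cris} and Definition~\ref{def:good}(iii), $\xi$ is isolated in its fiber over $\W$. So after shrinking, $E$ is finite over a polydisc $\Omega$. It follows that $\dim X=r+u$, and that every component of $E$ has dimension $r$ and surjects onto $\Omega$. The points of dominant weight are therefore dense.

We may assume that the classes $c_\alpha$ are nowhere zero on $E$. Condition (iii) holds at each point of dominant weight, by Proposition~\ref{prop:E}(2) and the finiteness of the fibers.
\end{proof}

\begin{defn}
A \emph{leaf} is a polydisc $\Omega$ as above, with a map $\Omega\to X$ and a generic triangulation $\F$ over $\Omega$. We require that the weight of $\F$ be the inclusion $\Omega\subset\W$, that each $c_\alpha(\F)$ be nowhere zero, and that the points of dominant weight be good.
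\end{defn}

In Lemma~\ref{lem:accumulate}, the map $E_{\on{red}}\to\Omega$ is generically \'etale, as we are in characteristic zero. So it is \'etale at some good point, and $E_{\on{red}}$ contains a leaf.

\subsection{Twins}

Fix a leaf and a simple root $\alpha$. Put $D_\alpha=\F(V_\alpha)$, with submodule $\cL=\R(\delta_\alpha)$ and quotient map $\pi:D_\alpha\to\R$. Triangulations inducing the same $P_\alpha$-structure as $\F$ correspond to invariant line subbundles of $D_\alpha$. Let $m\equiv\langle\alpha,\lambda_0\rangle\pmod N$ be positive, and let $\Omega_m\subset\Omega$ be the slice $w_\alpha=m$. On it $z^m\delta_\alpha^{-1}$ is unramified.

\begin{lem}\label{lem:twin}
Over $\Omega_m$, the inclusion $\cL\subset t^{-m}\cL$ extends to a surjection $\pi':D_\alpha\to t^{-m}\cL$. Its kernel $\cL'$ is isomorphic to $\R(z^m)$, and
\begin{equation}\label{eq:congruence}
\cL+t^mD_\alpha=\cL'+t^mD_\alpha.
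\end{equation}
The corresponding triangulation $\F'$ is generic and has the same weight as $\F$, and $c_\alpha(\F')$ is nowhere zero.
\end{lem}

We call $\F'$ the \emph{twin} of $\F$ at $\alpha$. Note that $\F'(W)=\F(W)$ for every $P_\alpha$-module $W$.

\begin{proof}
By Fact~\ref{fact:rankone}(2), the image of $c_\alpha(\F)$ in $H^1(t^{-m}\cL)$ vanishes at each point of $\Omega_m$. So it vanishes, and $\pi'$ exists. At a point, the image of $\pi'$ is $t^{-j}\cL$ for some $0\leq j\leq m$, and $c_\alpha(\F)$ dies in $H^1(t^{-j}\cL)$. The same fact forces $j=m$. Thus $\pi'$ is surjective, and taking determinants identifies $\cL'$. We have $\cL\subset\cL'+t^mD_\alpha$. Both $\cL$ and $\cL'$ give rank one direct summands of $D_\alpha/t^m$, so \eqref{eq:congruence} holds.

The parameter of $\F'$ is
\[
\delta'_\eta=\delta_\eta\cdot(z^m\delta_\alpha^{-1})^{\langle\eta,\alpha^\vee\rangle}=\delta_{s_\alpha\eta}\cdot z^{m\langle\eta,\alpha^\vee\rangle}.
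\]
The first expression shows that the weight is unchanged, and the second that $\F'$ is generic. If $c_\alpha(\F')$ vanished at a point, $\pi'$ would split there. But $H^0(\R(z^m))=H^0(\R(z^m\delta_\alpha^{-1}))=0$, so there is no non-zero map $t^{-m}\cL\to D_\alpha$.
\end{proof}

A tangent vector to $X$ at $x$ gives a class in $H^1(D_x(\fh))$. A triangulation $\mathcal G$ at $x$ lifts over the tangent vector exactly when the image of this class in $H^1(\mathcal G(\fh/\fb))$ is zero. The next lemma is the transversality which underlies \cite{gm98} and \cite{chenevier}.

\begin{lem}\label{lem:transverse}
At a point of $\Omega_m$, the image of the tangent space of $\Omega$ in $H^1(\F'(\fh/\fb))$ is the line $H^1(\F'(\fp_\alpha/\fb))$.
\end{lem}

\begin{proof}
The $P_\alpha$-structure lifts along $\Omega$, so the image is contained in this line. Suppose that a tangent vector to $\Omega$ maps to zero. Then $\F'$ lifts over $L[\epsilon]$. The lifts of $\F$ and $\F'$ induce the same $P_\alpha$-structure, since $H^0(\F(\fh/\fp_\alpha))=0$. So $\cL'$ lifts to a subbundle $\R(\theta)$ of $D_\alpha$ over $L[\epsilon]$.

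The map $\pi:\R(\theta)\to\R$ is non-zero modulo $\epsilon$, so it becomes an isomorphism after inverting $t$. Hence $\R(\theta)$ is crystalline, and $w(\theta)=m$ in $L[\epsilon]$. Now $w(\theta)$ is a root of the Sen polynomial of $D_\alpha$, so $m(m-w_\alpha)=0$ in $L[\epsilon]$. Thus $dw_\alpha$ kills the tangent vector. Since $w_\alpha$ is a coordinate on $\Omega$, the image is non-zero.
\end{proof}

\subsection{Lowering Along a Root String}

By a \emph{string module} we mean an irreducible $P_\alpha$-subquotient $W$ of $\fn_\alpha$. Its weights form an $\alpha$-string $\gamma_0,\gamma_0+\alpha,\ldots,\gamma_0+l\alpha$ of positive roots other than $\alpha$. As a $B$-module, $W\simeq\on{Sym}^lV_\alpha\otimes\gamma_0$. For $i\in\{0,1\}$ we therefore have
\[
\F(W)(i)=\on{Sym}^lD_\alpha\otimes\R(\psi),\qquad\psi=\delta_{\gamma_0}\chi^i.
\]
The quotient $W\to\gamma_0$ induces the map $\on{Sym}^l\pi$ for $\F$, and the map $\on{Sym}^l\pi'$ for $\F'$. We call the images of a cohomology class under these maps its \emph{lowest components} for $\F$ and $\F'$.

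\begin{lem}\label{lem:string}
Suppose we are given finitely many non-zero sections $e$ over $\Omega$ of bundles $H^1(\F(W)(i))$, where each $W$ is a string module and each $i$ is $0$ or $1$. Then there is a point of $\Omega$ of dominant weight at which the lowest component for $\F'$ of every $e$ is non-zero.
\end{lem}

\begin{proof}
Filter $\F(W)(i)$ by the submodules
\[
M_j=\cL^j\cdot\on{Sym}^{l-j}D_\alpha\otimes\R(\psi)\simeq\on{Sym}^{l-j}D_\alpha\otimes\R(\psi_j),\qquad\psi_j=\delta_\alpha^j\psi.
\]
For each $e$, let $j$ be maximal with $e\in H^1(M_j)$. Let $g\neq0$ be the image of $e$ in $H^1(M_j/M_{j+1})=H^1(\R(\psi_j))$. Replace $\Omega$ by a smaller polydisc, centered at a dominant point, on which each $g$ is nowhere zero. Take $m$ large. Over $\Omega_m$, let $g'$ be the image of $e$ under the surjection
\[
\on{Sym}^{l-j}\pi':M_j\to\R(\theta),\qquad\theta=(z^{-m}\delta_\alpha)^{l-j}\psi_j.
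\]

We claim that $g'\neq0$. The root $\gamma_0+j\alpha$ involves some simple root $\beta\neq\alpha$. Vary $w_\beta$ through its congruence class modulo $N$, allowing negative values, and hold the other coordinates fixed. Then $w(\psi_j)$ runs through a full arithmetic progression of integers, whose difference does not depend on $m$. Since $m$ is large, there is a point $y\in\Omega_m$ at which $w(\psi_j)$ is an integer with $-m<w(\psi_j)\leq0$.

At $y$, the map $H^1(t^m\R(\psi_j))\to H^1(\R(\psi_j))$ is zero by Fact~\ref{fact:rankone}(2). So $g$ has non-zero image in $H^1(\R(\psi_j)/t^m)$. By \eqref{eq:congruence}, the map $M_j\to\R(\psi_j)/t^m$ factors through $\on{Sym}^{l-j}\pi'$. Hence $g'$ is non-zero at $y$, which proves the claim.

Since $\pi'$ restricts to the inclusion on $\cL$, the lowest component of $e$ for $\F'$ is the image of $g'$ under
\[
H^1(\R(\theta))\to H^1(t^{-jm}\R(\theta)).
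\]
The function $w(\theta)$ is non-constant on $\Omega_m$, so this map of line bundles is generically an isomorphism, again by Fact~\ref{fact:rankone}(2). Thus each lowest component is a non-zero section of a line bundle on the polydisc $\Omega_m$. The dominant weights are Zariski dense in $\Omega_m$, so at one of them all these sections are non-zero.
\end{proof}

\begin{prop}\label{prop:goodtwin}
In Lemma~\ref{lem:string}, where the list of sections may be empty, the point may be chosen so that its twin is a good point.
\end{prop}

\begin{proof}
Condition (iii) of Definition~\ref{def:good} is the same for a point and its twin. By Lemma~\ref{lem:twin}, it remains to arrange that $c_\beta(\F')\neq0$ for the simple roots $\beta\neq\alpha$.

The string module $W_\beta$ with lowest weight $\beta$ is a quotient of $\fn_\alpha$. So $P_\alpha$ has a quotient which is the semidirect product of $W_\beta$ with a Levi subgroup. This quotient acts on $W_\beta$ by affine transformations, which gives an extension of the trivial $P_\alpha$-module by $W_\beta$. Let $e_\beta\in H^1(\F(W_\beta))$ be the resulting class.

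As a $B$-module, the pushout of this extension along $W_\beta\to\beta$ is $V_\beta$. So, up to a non-zero constant, the lowest components of $e_\beta$ for $\F$ and $\F'$ are $c_\beta(\F)$ and $c_\beta(\F')$. In particular $e_\beta\neq0$. Now add the $e_\beta$ to the list of sections and apply Lemma~\ref{lem:string}.
\end{proof}

\section{The Density Criterion}\label{sec:density}

\subsection{Ordering the Roots}

Number the simple roots $\alpha_1,\ldots,\alpha_r$. Order the positive roots lexicographically by their coefficients, comparing those of $\alpha_1$ first. The span $\fn_{\geq\gamma}$ of the root spaces of the roots $\gamma'\geq\gamma$ is a $B$-submodule of $\fn$.

We use the following standard fact \cite{abs}. Let $J$ be a set of simple roots, and prescribe coefficients, not all zero, for the simple roots outside $J$. Then the roots with these coefficients, if there are any, span an irreducible module for the Levi subgroup attached to $J$.

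\begin{lem}\label{lem:roots}
Let $\gamma$ be a positive root which is not simple. There are a simple root $\alpha$ and a $P_\alpha$-module $\fa$ with $\fn_{\geq\gamma}\subset\fa\subset\fn_\alpha$, such that $\fa$ has a string module $W$ as a quotient, and both $\gamma$ and $\gamma-\alpha$ are weights of $W$.
\end{lem}

\begin{proof}
Let $s$ be maximal such that $\gamma-\alpha_s$ is a root, and put $\alpha=\alpha_s$. Let $c_0\geq1$ be the coefficient of $\alpha$ in $\gamma$. For $c\geq c_0$, let $U_c$ be the set of roots which have the same first $s-1$ coefficients as $\gamma$, and $s$th coefficient $c$. We claim that for $\gamma'\in U_c$, all the coefficients of $\gamma'-\gamma$ are non-negative.

A non-empty $U_c$ spans an irreducible module for the Levi subgroup of $\{\alpha_{s+1},\ldots,\alpha_r\}$, so it suffices to treat its lowest weight $\eta_c$. By the choice of $s$ we have $\eta_{c_0}=\gamma$. Let $c>c_0$. Then $\eta_c-\alpha_i$ is a root for some $i\geq s$. If the first $s-1$ coefficients vanish, this is because $\eta_c$ is not simple. Otherwise it is because $\eta_c$ and $\gamma$ are weights of one irreducible module for the Levi subgroup of $\{\alpha_s,\ldots,\alpha_r\}$, in which $\eta_c$ is not lowest. Since $\eta_c$ is lowest in $U_c$, we must have $i=s$. So $\eta_c-\alpha\in U_{c-1}$, and the claim follows by induction.

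Let $\fa$ be the span of the $\alpha$-strings through the roots $\gamma'\geq\gamma$. Since $\gamma>\alpha$, it lies in $\fn_\alpha$. It is the $P_\alpha$-module generated by the $B$-module $\fn_{\geq\gamma}$. Let $\fa'\subset\fa$ be the span of the strings other than that of $\gamma$. If $\fa'$ were not $P_\alpha$-stable, there would be a root $\gamma'=\gamma-\alpha_i+j\alpha$ with $i\neq s$ and $\gamma'\geq\gamma$. The inequality forces $i>s$ and $j\geq1$, contradicting the claim. So we may take $W=\fa/\fa'$.
\end{proof}

\subsection{Tangent Spaces}

We now prove Theorem~\ref{thm:local}. Let $Y_0\subset X$ be the reduced Zariski closure of the good points, and let $Y$ be an irreducible component of $Y_0$. Let $U$ be any dense Zariski open subset of $Y$ on which $Y_0$ is smooth. There are good points over $U$. For each of them, Lemma~\ref{lem:accumulate} shows that $E_{\on{red}}$ maps to $Y_0$, and so to $U$ when $E$ is small.

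For a good point $\xi=(x,\F)$ over $U$, consider the map
\begin{equation}\label{eq:ks}
T_xU\to H^1(\F(\fh/\fb)).
\end{equation}
Tate duality identifies the dual of the target with $H^1(\F(\fn)(1))$. Let
\[
\N_\xi\subset H^1(\F(\fn)(1))
\]
be the annihilator of the image of \eqref{eq:ks}. Over $E_{\on{red}}$, the maps \eqref{eq:ks} form a map of vector bundles, and $\N_\xi$ is the kernel at $\xi$ of the dual map.

\begin{lem}\label{lem:drop}
Let $\xi$ be a good point on a leaf which maps to $U$. Suppose that its twin $\xi'$ at $\alpha$ is good. Then $\N_{\xi'}=\N_\xi\cap H^1(\F(\fn_\alpha)(1))$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:transverse}, $\N_{\xi'}$ annihilates the line $H^1(\F'(\fp_\alpha/\fb))$. So it lies in $H^1(\F'(\fn_\alpha)(1))=H^1(\F(\fn_\alpha)(1))$. The pairing of this space with $T_xU$ depends only on the $P_\alpha$-structure, which $\F$ and $\F'$ share.
\end{proof}

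\begin{prop}\label{prop:vanish}
There is a good point $\xi$ over $U$ with $\N_\xi=0$.
\end{prop}

\begin{proof}
Suppose that the minimum $d$ of $\dim\N_\xi$ is positive. Let $\gamma(\xi)$ be the largest root $\gamma$ such that $\N_\xi\subset H^1(\F(\fn_{\geq\gamma})(1))$. Among the good points over $U$ with $\dim\N_\xi=d$, choose one for which $\gamma=\gamma(\xi)$ is minimal.

Take $E$ small around $\xi$. By semicontinuity $\dim\N\leq d$ on $E_{\on{red}}$. Equality holds at the good points, which are dense, so it holds everywhere. Thus $\N$ is a subbundle. After shrinking $E$, the root $\gamma(\cdot)$ is at most $\gamma$ at every point, and by minimality it equals $\gamma$ at the good points. So $\N\subset H^1(\F(\fn_{\geq\gamma})(1))$ over $E_{\on{red}}$. Restrict to a leaf $\Omega\subset E_{\on{red}}$.

Suppose first that $\gamma=\alpha$ is simple. By Proposition~\ref{prop:goodtwin}, some good point $\xi_1$ of $\Omega$ has a good twin $\xi_1'$ at $\alpha$. Since $\gamma(\xi_1)=\alpha$, the space $\N_{\xi_1}$ is not contained in $H^1(\F(\fn_\alpha)(1))$. Lemma~\ref{lem:drop} gives $\dim\N_{\xi_1'}<d$, a contradiction.

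Suppose next that $\gamma$ is not simple, and take $\alpha$, $\fa$, and $W$ from Lemma~\ref{lem:roots}. The bundle $\N$ lies in $H^1(\F(\fa)(1))$. Its image in $H^1(\F(W)(1))$ is non-zero, because the map $\fn_{\geq\gamma}\to\gamma$ factors through the image of $\fn_{\geq\gamma}$ in $W$. Choose a section of $\N$ over $\Omega$ with non-zero image $e$. By Proposition~\ref{prop:goodtwin}, there is a good point $\xi_1$ of $\Omega$ with good twin $\xi_1'$, at which the lowest component of $e$ for $\F'$ is non-zero.

Since $\fa\subset\fn_\alpha$, Lemma~\ref{lem:drop} gives $\N_{\xi_1'}=\N_{\xi_1}$, which has dimension $d$. The minimality of $\gamma$ then gives
\[
\N_{\xi_1'}\subset H^1(\F'(\fn_{\geq\gamma})(1)).
\]
But the lowest weight of $W$ is at most $\gamma-\alpha$, so $\fn_{\geq\gamma}$ maps to zero in the lowest quotient of $W$. Hence the lowest component of $e$ for $\F'$ vanishes at $\xi_1$. This is again a contradiction.
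\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $\xi=(x,\F)$ as in Proposition~\ref{prop:vanish}. The condition $\N=0$ is open on $E_{\on{red}}$, so we may assume that $\xi$ lies on a leaf $\Omega\subset E_{\on{red}}$ mapping to $U$. The map \eqref{eq:ks} is surjective, and its target has dimension $u$. Since $E\to X$ is unramified, the $r$-dimensional space $T_\xi\Omega$ embeds in its kernel. Therefore
\[
\dim Y=\dim T_xU\geq r+u=\dim X,
\]
and $Y$ is an irreducible component of $X$.

It follows that the kernel of \eqref{eq:ks} is exactly $T_\xi\Omega$. By Proposition~\ref{prop:E}(2), a crystalline vector in $T_xU$ lies in this kernel and does not change the weight, so it is zero. Finally, $U$ may be any sufficiently small dense Zariski open subset of $Y$, and in particular one on which $X$ is smooth. The points we have produced are therefore Zariski dense in $Y$.
\end{proof}

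\end{document}
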